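\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}
\renewcommand{\theTheorem}{\Alph{Theorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{remark*}{Remark}

\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Cb}{\mathbb{C}}
\newcommand{\Qb}{\mathbb{Q}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Qc}{\mathcal{Q}}
\newcommand{\Crit}{\mathrm{Crit}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\step}[1]{\medskip\noindent\emph{\textbf{#1}}}

\title[Explicit sparsity of postcritically finite maps]{Explicit sparsity of postcritically finite maps of $\Pb^k$: an approach through Chern classes}
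\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gauthier, Taflin and Vigny proved that, for $k,d\geq2$, the postcritically finite (PCF) endomorphisms of degree $d$ of $\Pb^k$ lie in some strict subvariety of the space of all endomorphisms. We give an explicit such subvariety for all $k,d\geq2$. More precisely, we show that if the critical hypersurface satisfies any orbit relation, then it satisfies one of length at most $\max\{36,k+14\}$. In large degree, we obtain criteria which involve no iteration. In particular, the critical curve of a PCF endomorphism of $\Pb^2$ of degree $d\geq250$ is never smooth. This fails for $d=2$.

The main tool is an inequality of Miyaoka type, applied to the fibered square of an iterate.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Let $k,d\geq2$ and let $\End_d^k$ be the space of endomorphisms of degree $d$ of the complex projective space $\Pb^k$. Given $f\in\End_d^k$ with homogeneous lift $F$, we denote by $R_f$ the divisor of the Jacobian $\det DF$, which has degree $(k+1)(d-1)$, and by $\Crit(f)$ its support. The map $f$ is \emph{postcritically finite} (PCF) if the union of the forward images of $\Crit(f)$ is a hypersurface.

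Gauthier, Taflin and Vigny \cite[Theorem~B]{GTV} proved that the PCF maps are contained in a strict subvariety of $\End_d^k$. Their proof goes by contradiction, through arithmetic equidistribution, and it does not identify the subvariety. In particular, it gives no way to check that a given map lies outside of it. In this article, we
\begin{itemize}
\item show that the maps having \emph{any} critical relation form a strict closed subvariety of $\End_d^k$, and describe it exactly, for all $k,d\geq2$;
\item show that, in large degree, a PCF map is already degenerate as a ramified covering, in a sense which does not refer to its dynamics.
\end{itemize}

To state the first result, consider the effective divisors
\[P_n(f):=R_f+f_*R_f+\cdots+(f^n)_*R_f,\qquad n\geq0.\]
They are given by resultants. Indeed, if $l_1,\ldots,l_k$ are linear forms, then
\[\mathrm{Res}(\det DF,\,l_1\circ F^i,\ldots,l_k\circ F^i)\]
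is an equation of $(f^i)_*R_f$, evaluated at the point $l_1\wedge\cdots\wedge l_k$.

A \emph{critical relation of length $n\geq1$} is an irreducible subvariety $\Gamma\subset\Crit(f)\times\Crit(f)$ of dimension $k-1$ on which $f^n(x)=f^b(y)$ for some $0\leq b\leq n$. We exclude the trivial case where $b=n$ and $\Gamma$ lies in the diagonal. Thus $P_n(f)$ is reduced if and only if $R_f$ is reduced and $f$ has no critical relation of length at most $n$. A PCF map always has a critical relation.

\begin{Theorem}[Critical relations are short]\label{tm:short}
Let $k,d\geq2$ and $N_k:=\max\{36,k+14\}$. If $f\in\End_d^k$ and $P_{N_k}(f)$ is reduced, then $P_n(f)$ is reduced for all $n$. Moreover,
\[V_d^k:=\{f\in\End_d^k\,:\ P_{N_k}(f)\text{ is not reduced}\}\]
is a strict closed subvariety of $\End_d^k$, defined over $\Qb$, which contains all PCF maps.
\end{Theorem}

Hence a map is not PCF as soon as one explicit polynomial is squarefree. The number of iterates involved does not depend on $d$. Nothing of the kind holds on $\Pb^1$, where a first critical relation can be arbitrarily long.

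Fakhruddin \cite{Fakhruddin} showed that a very general endomorphism has no non-trivial preperiodic subvariety. Ingram, Ramadas and Silverman \cite{IRS} raised the question answered in \cite{GTV}. They treated PCF maps with $d\geq3$ and tail length at most $2$ by studying the first images of the critical hypersurface, and we follow this point of view. Recently, Gauthier and Taflin \cite{GT} extended the method of \cite{GTV} to other subvarieties. They showed for instance that the endomorphisms of $\Pb^2$ with a special curve of bounded degree are not Zariski dense. The exceptional subvarieties are again not explicit.

\medskip

We now turn to large degrees. By \cite[Theorem~15]{IRS}, a general $f\in\End_d^2$ has a smooth critical curve, and such a curve is never periodic. We show that it is not preperiodic either.

\begin{Theorem}[The critical curve of a PCF map is singular]\label{tm:smooth}
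Let $d\geq250$. If $f\in\End_d^2$ is PCF, then the divisor $R_f$ is not a smooth curve. In other words, all PCF maps lie in the hypersurface $\{\mathrm{Disc}(\det DF)=0\}$.
\end{Theorem}

Some restriction on $d$ is necessary: there are quadratic Latt\`es maps whose critical curve is a smooth cubic, see Example~\ref{ex:lattes}. In higher dimension, we obtain a different discriminant.

\begin{Theorem}[Self-tangency of the branch locus]\label{tm:tangency}
Let $k\geq3$ and $d\geq4k+4$. If $f\in\End_d^k$ is PCF, then there is a hyperplane $L$ such that the restriction of $f$ to the singular scheme of the hypersurface $f^*L$ is not a closed embedding. The maps with this property form a strict closed subvariety of $\End_d^k$.
\end{Theorem}

The conditions in Theorems~\ref{tm:smooth} and~\ref{tm:tangency} are unchanged when $f$ is replaced by $A\circ f\circ B$ with $A,B\in\mathrm{PGL}(k+1)$. A single check thus rules out a whole double coset.

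\begin{remark*}
It is natural to ask whether $R_f$ fails to be a normal hypersurface for every PCF map with $(k,d)\neq(2,2)$. We prove this only in the range of Theorem~\ref{tm:smooth}. We do not claim that any of our constants is sharp.
\end{remark*}

Let us explain the strategy for Theorem~\ref{tm:short}. A long first relation produces a divisor of huge degree, but of small sectional genus, in the fibered square $\{f^7(x)=f^7(y)\}$. By a theorem of Bogomolov \cite{Bog1}, made effective by Miyaoka \cite{Miy2}, curves of small genus on a surface of general type with $c_1^2>c_2$ have bounded degree. The difficulty is that we have no control on the singularities of the fibered square, hence on the Chern numbers of a resolution. We thus extend Miyaoka's inequality to subsheaves of the cotangent bundle. We then show that the subsheaf generated by the ambient differentials satisfies $c_1^2>c_2$, whatever the singularities are. For Theorem~\ref{tm:smooth}, we use the fibered square of $f$ itself and add up the contributions of the postcritical curves. Fibered products of generic coverings of the plane were used in a non-dynamical context by Kulikov \cite{Kulikov}.

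\subsection*{Organization of the article}
Section~\ref{sec:miyaoka} contains the inequality for subsheaves of the cotangent bundle. In Section~\ref{sec:square}, we apply it to the fibered square of an iterate. Section~\ref{sec:plane} describes the endomorphisms of $\Pb^2$ with a smooth critical curve. The three theorems are proved in Section~\ref{sec:proofs}. No result of \cite{GTV} is used.

\section{Curves of small genus on a surface}\label{sec:miyaoka}

\subsection{Classical inequalities}
In this section, $S$ is a smooth complex projective surface. If $h$ is nef and big, the Hodge index theorem gives $(A^2)(h^2)\leq(A\cdot h)^2$ for every class $A$, and
\begin{equation}\label{eq:hodge}
(A\cdot B)(h^2)\leq2(A\cdot h)(B\cdot h)\quad\text{when $A$ and $B$ are nef.}
\end{equation}
We also rely on two known results. The first one extends a theorem of Sakai \cite{Sakai}.

\begin{theorem}[Miyaoka {\cite[Remark~4.18]{Miy1}}, see also \cite{Langer}]\label{tm:MS}
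Let $E$ be a simple normal crossing divisor on $S$. If $\Ec\subset\Omega^1_S(\log E)$ is locally free of rank $2$ and $c_1(\Ec)$ is pseudo-effective, then $c_1(\Ec)^2\leq3c_2(\Ec)$.
\end{theorem}

\begin{theorem}[Bogomolov \cite{Bog2}]\label{tm:Bog}
Let $\Ec$ be a rank $2$ bundle on $S$ with $c_1^2>4c_2$. Then there is an exact sequence $0\to L_1\to\Ec\to L_2\otimes\mathcal I\to0$, where $L_1,L_2$ are line bundles and $\mathcal I$ is an ideal of finite colength, such that $(L_1-L_2)^2\geq c_1^2-4c_2$ and $(L_1-L_2)\cdot A>0$ for all ample $A$.
\end{theorem}

\subsection{An orbifold inequality for subsheaves}
If $Z$ is a reduced projective curve whose components have geometric genera $g_i$, we set
\[\ell(Z):=\sum_i(2g_i-2).\]
For $\Fc=\Omega^1_S$ and $Z$ irreducible, the next inequality is due to Miyaoka \cite[Theorem~1.3]{Miy2}, and Sabatino \cite{Sabatino} gave a logarithmic version. As in these works, we build a bundle of logarithmic forms on a ramified cover.

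\begin{proposition}\label{prop:orbifold}
Let $\Fc\subset\Omega^1_S$ be locally free of rank $2$, with Chern classes $c_1,c_2$, and assume $c_1$ is big. Let $Z\subset S$ be a reduced curve such that $\Fc=\Omega^1_S$ at the generic points of $Z$, and let $\ell:=\ell(Z)$. Then for any rational number $0<\alpha\leq1/2$,
\begin{equation}\label{eq:orbifold}
(c_1+\alpha Z)^2\leq3c_2+3\alpha\ell+\tfrac32\alpha^2\left(Z^2+K_S\cdot Z-\ell\right).
\end{equation}
\end{proposition}

\begin{proof}
By adjunction, the last term is $3\alpha^2\delta(Z)$, where $\delta(Z)$ is the sum of the delta invariants of the singular points of $Z$.

\step{Step 1: Reduction to double points.} Blow up a point of multiplicity $m\geq3$ of $Z$. Replace $\Fc$ by its pull-back and $Z$ by its strict transform. The right-hand side of \eqref{eq:orbifold} drops by $\frac32\alpha^2m(m-1)$. The left-hand side drops by $\alpha^2m^2$, which is not larger. It thus suffices to treat the new pair.

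We can therefore assume that, at each singular point $p$, the curve $Z$ is given by $y^2=x^{n}$ in analytic coordinates, with $n=n_p\geq2$. Then $\delta(Z)=\sum_p\lfloor n_p/2\rfloor$. Let $\nu$ be the number of nodes, i.e.\ of points with $n_p=2$.

\step{Step 2: Modification above the double points.} Let $\sigma:\tilde S\to S$ be the minimal sequence of blow-ups such that the strict transform $\tilde Z$ is smooth and has normal crossings with the reduced exceptional divisor $E$. The components $E_v$ of $E$ above $p$ correspond to valuations $v$ which are monomial in $(x,y)$. Let $G_p$ be the part of $\sigma^*Z-\tilde Z$ above $p$, and let $Y_p:=\sum_vv(y)E_v$. The coefficient of $E_v$ in $G_p$ is $\min\{2v(y),nv(x)\}$. The curve $\tilde Z$ meets only the component for which $(v(x),v(y))$ is $(1,n/2)$ if $n$ is even, and $(2,n)$ if $n$ is odd. It meets it twice in the first case and once in the second. Hence
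\[G_p\leq2Y_p\quad\text{and}\quad G_p\cdot\tilde Z=-G_p^2=2n_p.\]

Near $p$, choose a basis $\omega_1,\omega_2$ of $\Fc$ such that $\omega_2$ restricts to the zero form on the smooth curve $\{y=0\}$. This is possible since the local ring of this curve is principal. Then $\omega_2=ya\,dx+b\,dy$ with $a,b$ holomorphic, so $\sigma^*\omega_2$ is a section of $\Omega^1_{\tilde S}(\log E)(-Y_p)$. If $p$ is a node, the same holds for $\sigma^*\omega_1$. Set
\[B_1:=\frac\alpha2\sum_{n_p=2}G_p\quad\text{and}\quad B_2:=\frac\alpha2\sum_{p}G_p.\]

Pick $q\geq1$ with $q\alpha/2\in\mathbb Z$. By Kawamata's lemma \cite[Proposition~4.1.12]{Laz}, there is a finite cover $\pi:S'\to\tilde S$, with $S'$ smooth, such that $\pi^*(\tilde Z+E)=q(Z'+E')$ and $Z'+E'$ has simple normal crossings. Let $\Fc'$ be the bundle which equals
\[\Oc(\pi^*B_1)\,\omega_1\oplus\Oc(\pi^*B_2)\,\omega_2\]
near $E'$, and $\pi^*\sigma^*\Fc$ elsewhere. Since $\frac\alpha2G_p\leq Y_p$, we have $\Fc'\subset\pi^*\Omega^1_{\tilde S}(\log E)$. From now on, we divide all degrees on $S'$ by $\deg\pi$ and we omit pull-backs. Then
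\[c_1(\Fc')=c_1+B_1+B_2\quad\text{and}\quad c_2(\Fc')=c_2+B_1\cdot B_2=c_2-\alpha^2\nu.\]

\step{Step 3: Modification along the curve.} Restricting forms to $\tilde Z$ maps $\Fc'$ to the line bundle $\pi^*K_{\tilde Z}(E)$ on the scheme $\pi^{-1}(\tilde Z)$. The image $\Lc$ is invertible. Indeed, away from $E'$ it is the pull-back of a subsheaf of $K_{\tilde Z}$ which is non-zero on every component. Near $E'$, each of the two generators is sent either to $0$ or to a local generator times a power of the equation of $E'$.

Let us bound $\deg\Lc$. If $n_p\geq3$, the component $E_v$ met by $\tilde Z$ has $v(y)\geq2$. The form $\omega_2|_{\tilde Z}$ vanishes there to order at least $v(y)-1$. The coefficient of $E_v$ in $B_2$ is $\alpha v(y)\leq v(y)-1$. So $\Lc\subset\pi^*K_{\tilde Z}$ except above the nodes. As $B_1\cdot\tilde Z=2\alpha\nu$, we get $\deg\Lc\leq\ell+2\alpha\nu$.

Let $Z_\alpha:=q\alpha Z'$ and
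\[\Ec:=\ker\left(\Fc'\to\Lc|_{Z_\alpha}\right)\otimes\Oc(Z_\alpha).\]
This sheaf is locally free. Let $z$ be a local equation of $\tilde Z$. A section of the kernel can be written as $z^\alpha\theta+b\,dz$, with $\theta$ logarithmic along $E'$ and $b$ holomorphic. Dividing by $z^\alpha$ gives $\theta+bz^{1-\alpha}dz/z$. Hence $\Ec\subset\Omega^1_{S'}(\log(Z'+E'))$. The usual formulas for an elementary modification give
\[c_1(\Ec)=c_1+B_1+B_2+\alpha\tilde Z=\sigma^*(c_1+\alpha Z)-\frac\alpha2\sum_{n_p\geq3}G_p,\]
\[c_2(\Ec)=c_2(\Fc')+\alpha\deg\Lc\leq c_2+\alpha\ell+\alpha^2\nu.\]
In particular $c_1(\Ec)$ is big, and Theorem~\ref{tm:MS} yields
\[(c_1+\alpha Z)^2\leq3c_2+3\alpha\ell+3\alpha^2\nu+\alpha^2\sum_{n_p\geq3}\frac{n_p}2.\]
Since $n/2\leq3\lfloor n/2\rfloor$, the last two terms add up to at most $3\alpha^2\delta(Z)$.
\end{proof}

\section{The fibered square of an iterate}\label{sec:square}

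\subsection{Notations}
We write $r:=k+1$. If $g$ is an endomorphism of $\Pb^k$ of degree $D$, we let
\[Y_g:=\{(x,y)\in\Pb^k\times\Pb^k\,:\ g(x)=g(y)\}\]
with its scheme structure, and we also denote the two projections by $x$ and $y$. They are finite, flat and generically \'etale. Thus $Y_g$ is a reduced local complete intersection of pure dimension $k$. It is smooth at $(x,y)$ unless both $x$ and $y$ are critical. The bundles $x^*\Oc(1)$ and $y^*\Oc(1)$ have the same $D$-th power. We denote by $h$ their common numerical class.

\begin{lemma}\label{lm:Wf}
Assume $P_1(f)$ is reduced. Then $Y_f$ is the union of the diagonal and of an irreducible variety $W_f$ with $h^k\cdot W_f=d^k-1$. They meet along $\Delta:=\{(x,x):x\in\Crit(f)\}$. At the generic points of $\Delta$, the variety $W_f$ is smooth and $y^*R_f$ is reduced on $W_f$.
\end{lemma}

\begin{proof}
Since $f_*R_f$ is reduced, the monodromy group of $f$ is generated by transpositions. Being transitive, it is the full symmetric group, so $W_f$ is irreducible. It can meet the diagonal only at critical points. Near a general critical point, $f(z,s)=(z,s^2)$ in suitable coordinates. Then $Y_f=\{(z,s,t):s^2=t^2\}$ and $W_f=\{s=-t\}$, and the lemma follows.
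\end{proof}

\subsection{Statement}
In the rest of the section, we assume that $P_7(f)$ is reduced. We set $g:=f^7$, $D:=d^7\geq128$ and $H:=Dh$. Our goal is the following.

\begin{proposition}\label{prop:degree}
Let $\mathcal Z\subset Y_g$ be irreducible of dimension $k-1$. Assume that, for a general $(x,y)\in\mathcal Z$, the map $g$ is \'etale at $x$ and at $y$, and $f^6(x)\neq f^6(y)$. Let $\Pi\subset\Pb^k$ be a general plane and $Z:=\mathcal Z\cap x^{-1}(\Pi)$. If $\ell(Z)\leq2r\,(h\cdot Z)$, then
\[h\cdot Z\leq120\,rD^{k+1}.\]
\end{proposition}

Let $W$ be the irreducible component of $Y_g$ containing $\mathcal Z$. The finite map $\psi:=(f^6,f^6)$ sends $W$ onto $W_f$. By Bertini's theorem, $Z$ is an irreducible curve and $\Sigma:=W\cap x^{-1}(\Pi)$ is an irreducible surface. The latter is a component of the reduced local complete intersection $Y_\Pi:=Y_g\cap x^{-1}(\Pi)$, which is smooth at the generic point of $Z$.

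Let $S$ be the minimal resolution of the normalization of $\Sigma$. We still denote by $Z$ its strict transform on $S$. The class $h$ is nef and big on $S$, and $h^2\leq D^k$.

The dualizing sheaf $\omega$ of $Y_\Pi$ has class $(rD-r-3)h$. On $S$, we can write $\omega=K_S+G$, where $G$ is supported above the singular locus of $Y_\Pi$. The non-exceptional part of $G$ is the conductor, which is effective. As $K_S$ is non-negative on the exceptional curves, the negativity lemma shows that $G$ is effective. Since $\ell(Z)\geq-2$, we obtain
\begin{equation}\label{eq:KZ}
K_S\cdot Z-\ell(Z)\leq rD\,(h\cdot Z).
\end{equation}

\subsection{Positivity of the ambient differentials}
Let $\mathcal A:=x^*\Omega^1_\Pi\oplus y^*\Omega^1_{\Pb^k}$, and let $\Fc\subset\Omega^1_S$ be the double dual of the image of $\mathcal A\to\Omega^1_S$. It is locally free of rank $2$, and it equals $\Omega^1_S$ at the generic point of $Z$.

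\begin{lemma}\label{lm:segre}
The class $c_1(\Fc)$ is big, $c_1(\Fc)\cdot h\leq rD\,h^2$, and
\[c_1(\Fc)^2-c_2(\Fc)\geq\left(\frac7{108}-\frac2D\right)r^2H^2.\]
\end{lemma}

\begin{proof}
Let $\sigma:S'\to S$ be a sequence of blow-ups such that the image $\Fc'$ of $\sigma^*\mathcal A\to\sigma^*\Fc$ is locally free. Then $\sigma_*c_1(\Fc')=c_1(\Fc)$.

\step{Step 1: Reduction to $\Fc'$.} Write $s_2:=c_1^2-c_2$. Choose a line bundle $L$ on $S$ such that $\mathcal A\otimes L$ and $\Fc\otimes L$ are globally generated. For a nef bundle of rank $2$ on a surface, the $a$-th symmetric power has $s_2a^3/6+O(a^2)$ independent sections. The inclusion $\Fc'\subset\sigma^*\Fc$ thus gives $s_2(\Fc'\otimes\sigma^*L)\leq s_2(\Fc\otimes L)$. Twisting by $L$ adds $3c_1\cdot L+3L^2$ on both sides, so $s_2(\Fc')\leq s_2(\Fc)$. It is therefore enough to prove the lemma for $\Fc'$, and we now work on $S'$.

Define a bundle $\Nc$ of rank $k$ by
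\begin{equation}\label{eq:normal}
0\longrightarrow\Fc'^\vee\longrightarrow\mathcal A^\vee\longrightarrow\Nc\longrightarrow0.
\end{equation}
It is globally generated. It is the image of $\Phi:=(D_xg,-D_yg):\mathcal A^\vee\to(g\circ x)^*T_{\Pb^k}$. Let $J$ be the divisor of the determinant of $\Nc\to(g\circ x)^*T_{\Pb^k}$. Then $c_1(\Nc)=rH-J$, and the ideal of $J$ is generated by the maximal minors of $\Phi$. In particular, $J\leq y^*R_g$. Set $j:=(J\cdot H)/H^2\geq0$.

\step{Step 2: We have $j\leq1/2$.} Let $E\subset W$ be a prime divisor contained in the singular locus of $Y_g$. There are $0\leq a,b\leq6$ such that $f^a(x)$ and $f^b(y)$ lie in $\Crit(f)$ for all $(x,y)\in E$. Since $f$ has no critical relation of length at most $7$, we have $a=b$ and $f^a(x)=f^a(y)$ on $E$. Hence $\psi(E)\subset\Delta$, so $f^6(x)\in\Crit(f)$ on $E$. The absence of short relations now forces $a=b=6$. Thus $f^6$ is \'etale at $x$ and at $y$ for a general $(x,y)\in E$. By Lemma~\ref{lm:Wf}, $W$ is smooth and $y^*R_g$ is reduced at such a point.

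The divisor $J$ lies above the singular locus of $Y_\Pi$, which is contained in that of $Y_g$ by Bertini's theorem. So the components of $J$ which are not contracted in $\Sigma$ are plane sections of such divisors $E$, and they have multiplicity one. Pushing forward by $\psi$, we find
\[j\leq\frac{\sum_EH^{k-1}\cdot E}{H^k\cdot W}\leq\frac{d^{k-1}\,r(d-1)}{d^k(d^k-1)}=\frac{k+1}{d+d^2+\cdots+d^k}\leq\frac12.\]

\step{Step 3: A lower bound for $c_2(\Nc)$.} By the Euler sequence, $(g\circ x)^*T_{\Pb^k}$ is the quotient of $\Oc(H)^{r}$ by $\Oc$. Write the preimage of $\Nc$ as $\Kc\otimes\Oc(H)$. Then $\Kc\subset\Oc^r$ is a bundle of rank $r$ with $c_1(\Kc)=-J$, and
\begin{equation}\label{eq:c2N}
c_2(\Nc)=\tbinom r2H^2-(r-1)J\cdot H+c_2(\Kc).
\end{equation}
We claim that
\begin{equation}\label{eq:c2K}
4c_2(\Kc)\geq J^2-j^2H^2.
\end{equation}

The key observation is that $\Phi$ has corank at most $2$ everywhere on $S'$. Indeed, the finite map $g$ is generically immersive on every subvariety. So the set where its differential has corank at least $3$ has codimension at least $3$, and its preimage under $y$ misses $\Sigma$.

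It follows that $\Oc^r\to\Kc^\vee$ has rank at least $r-2$ at every point. A general constant summand $\Oc^{r-2}\subset\Oc^r$ is then a subbundle of $\Kc^\vee$ outside a finite set. The quotient has projective dimension at most one, so it is torsion free. Its double dual $\Ec$ is a rank $2$ bundle with $c_1(\Ec)=J$ and $c_2(\Ec)\leq c_2(\Kc)$, and it contains $\Oc^2$.

If $4c_2(\Ec)\geq J^2$, the claim holds. Otherwise, take $L_1,L_2$ as in Theorem~\ref{tm:Bog}. The map $\Oc^2\to L_2$ is non-zero, so $L_2$ is effective and $0\leq(L_1-L_2)\cdot H\leq J\cdot H$. By the Hodge index theorem,
\[J^2-4c_2(\Ec)\leq(L_1-L_2)^2\leq j^2H^2.\]
This proves \eqref{eq:c2K}.

Since $\Nc$ is globally generated, we have $c_2(\Nc)\leq c_1(\Nc)^2=(r^2-2rj)H^2+J^2$. We use this to eliminate $J^2$ from \eqref{eq:c2N} and \eqref{eq:c2K}. As $j\leq1/2$ and $r\geq3$, we get
\[3c_2(\Nc)\geq\left(r^2-2r-2(r-2)j-j^2\right)H^2\geq\left(r^2-3r+\tfrac74\right)H^2\geq\tfrac7{36}r^2H^2.\]

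\step{Step 4: Conclusion.} The total Chern class of $\mathcal A^\vee$ is $(1+h)^{r+3}$. By \eqref{eq:normal},
\[c_1(\Fc')=c_1(\Nc)-(r+3)h,\qquad s_2(\Fc')=c_2(\Nc)-(r+3)h\cdot c_1(\Nc)+\tbinom{r+4}2h^2.\]
We have $(r+3)h\cdot c_1(\Nc)\leq2r^2H^2/D$, which gives the bound on $s_2$. It also gives $c_1(\Fc')^2\geq(\frac7{108}-\frac4D)r^2H^2>0$. Finally, $c_1(\Fc')\cdot h=((r-j)D-r-3)h^2$ is positive and at most $rD\,h^2$. In particular, $c_1(\Fc')$ is big.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:degree}]
Let $c_1,c_2$ be the Chern classes of $\Fc$, let $\ell:=\ell(Z)$, and set
\[\alpha:=\frac{2\,c_1\cdot h}{h\cdot Z}\leq\frac{2rD\,h^2}{h\cdot Z}\leq\frac{2rD^{k+1}}{h\cdot Z}.\]
It suffices to show that $\alpha\geq1/60$, so we can assume $\alpha\leq1/2$. The inequality \eqref{eq:orbifold} can be rewritten as
\[3(c_1^2-c_2)\leq\tfrac12(\alpha Z-2c_1)^2+3\alpha\ell+\tfrac32\alpha^2(K_S\cdot Z-\ell).\]
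The class $\alpha Z-2c_1$ is orthogonal to $h$, so its square is non-positive. The assumption on $\ell$ gives $\alpha\ell\leq4r^2H^2/D$. By \eqref{eq:KZ}, we have $\frac12\alpha^2(K_S\cdot Z-\ell)\leq\alpha r^2H^2$. Lemma~\ref{lm:segre} now yields
\[\alpha\geq\frac7{108}-\frac6D\geq\frac7{108}-\frac6{128}>\frac1{60}.\qedhere\]
\end{proof}

\section{Endomorphisms of $\Pb^2$ with a smooth critical curve}\label{sec:plane}

In this section, $f\in\End_d^2$ with $d\geq250$, and we assume that $C:=R_f$ is smooth. Then the differential of $f$ never vanishes. Near each point of $C$, we can thus write
\begin{equation}\label{eq:local}
f(z,s)=(z,\varphi(z,s)),\qquad C=\{\varphi_s=0\},\qquad(\varphi_{zs},\varphi_{ss})\neq(0,0)\text{ on }C.
\end{equation}
The cokernel $\Qc$ of $Df:T_{\Pb^2}\to f^*T_{\Pb^2}$ is a line bundle on $C$, with a resolution
\begin{equation}\label{eq:Q}
0\longrightarrow\Oc(1)^3\xrightarrow{\ DF\ }\Oc(d)^3\longrightarrow\Qc\longrightarrow0.
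\end{equation}
We deduce
\[\chi(\Qc)=\tfrac32(d-1)(d+4),\quad\chi(\Oc_C)=-\tfrac92(d-1)(d-2),\quad\deg\Qc=3(d-1)(2d-1).\]

\subsection{The branch curve}

\begin{lemma}\label{lm:birational}
The map $f|_C$ is birational onto its image.
\end{lemma}

\begin{proof}
Let $\tilde B$ be the normalization of $f(C)$ and let $\pi:C\to\tilde B$ be the induced map. Assume by contradiction that its degree $\delta$ is at least $2$. Let $M$ be the pull-back of $\Oc(1)$ to $\tilde B$, so that $\pi^*M=\Oc_C(d)$.

\step{Step 1: The map $\pi$ is \'etale and $\delta\leq3(d-1)$.} By \eqref{eq:Q}, the bundle $\Qc(-d)$ is generated by three sections. They define the map $u$ which sends $x$ to the line through $f(x)$ directed by the image of $D_xf$. This is the tangent line to $f(C)$, so $u$ factors through $\pi$. Thus $\Qc(-d)=\pi^*U$ for a line bundle $U$, and the three sections come from sections $u_0,u_1,u_2$ of $U$. In particular, $\delta$ divides
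\[\deg\Oc_C(d)-\deg\Qc(-d)=3(d-1).\]
In the coordinates \eqref{eq:local}, the map $(f,u)$ is $(z,\varphi,\varphi_z)$. If $\varphi_{ss}\neq0$, then $z$ is a coordinate on $C$. Otherwise, $\varphi_z$ is one. So $(f,u)$ is an immersion, and $\pi$ is \'etale.

\step{Step 2: A large linear system.} Since $d<\deg C$, we can view $E:=H^0(\tilde B,M)$ as a space of forms of degree $d$ on $\Pb^2$. It contains the components of $F$. By \eqref{eq:Q}, any section of $\Qc=\pi^*(U\otimes M)$ can be written as $\sum a_i\pi^*u_i$ with $a_i\in H^0(C,\pi^*M)$. Taking traces, we see that $E^3\to H^0(\tilde B,U\otimes M)$ is onto. As $\pi$ is \'etale,
\[n:=\dim E\geq\frac{\chi(\Qc)}{3\delta}=\frac{(d-1)(d+4)}{2\delta}=:n_0.\]
In particular $n\geq4$. The system $E$ defines a finite morphism from $\Pb^2$ onto a non-degenerate surface $X\subset\Pb^{n-1}$, through which $f$ factors.

\step{Step 3: The map $\Pb^2\to X$ is birational.} Write $f=\beta\circ\gamma$, where $\gamma$ is the map to the normalization of $X$. We have $\deg\beta=\deg X\geq2$, so $\beta$ ramifies along a curve by purity of the branch locus. Since $R_f$ is a prime divisor, $\gamma$ is \'etale outside a finite set. The complement of a finite set in $\Pb^2$ is simply connected. So $\gamma$ is Galois, and its group is a finite subgroup of $\mathrm{PGL}(3)$ acting with isolated fixed points. If $\tau\neq\mathrm{id}$ lies in this group and $\tau(p)=p$, then $D_p\tau-\mathrm{id}$ is invertible. Then $f\circ\tau=f$ gives $D_pf=0$, which is excluded. Hence $\gamma$ is birational and $\deg X=d^2$.

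\step{Step 4: Castelnuovo's bound.} A general linear section of $X$ of codimension $2$ consists of $d^2$ points in linearly general position in $\Pb^{n-3}$. They impose at least $\min\{d^2,i(n-3)+1\}$ conditions on forms of degree $i$, see \cite[Chapter~III]{ACGH}. For $i\leq3$, this number is at least $i(n_0-3)+1$, because $\delta\geq2$ gives $3n_0\leq d^2$. The first difference of a Hilbert function is at least the Hilbert function of a general hyperplane section. Applying this twice, we see that the space $E_3$ spanned by the products of three elements of $E$ satisfies
\[\dim E_3\geq\sum_{i=0}^3(4-i)\big(i(n_0-3)+1\big)=10n_0-20.\]
On the other hand, restriction to $C$ maps $E_3$ to $H^0(\tilde B,M^{3})$. The kernel consists of multiples of $\det DF$ by cubic forms, and $M^3$ is non-special. Thus
\[\dim E_3\leq10+\frac{\chi(\Oc_C(3d))}\delta=10+\frac{9(d-1)(d+2)}{2\delta}.\]
Together, these give $(d-1)(d+22)\leq60\delta\leq180(d-1)$. This contradicts $d\geq250$.
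\end{proof}

\subsection{Invariants of the fibered square}
By Lemma~\ref{lm:birational}, the divisor $P_1(f)$ is reduced, so Lemma~\ref{lm:Wf} applies.

\begin{lemma}\label{lm:invariants}
The surface $W_f$ is smooth along $\Delta$ and has only singularities of type $A_n$. Its minimal resolution $S$ is of general type, and
\[h^2=d^2-1,\qquad K_S\equiv3(d-2)h-\Delta,\qquad3c_2(S)-K_S^2\leq9d^4.\]
\end{lemma}

\begin{proof}
Near $\Delta$, the surface $W_f$ is given by $(\varphi(z,s)-\varphi(z,t))/(s-t)=0$. By \eqref{eq:local}, it is smooth, and it meets the diagonal along the reduced curve $\Delta$. The vector $\partial_s-\partial_t$ is tangent to $W_f$ along $\Delta$. So the normal bundle of $\Delta$ is $\ker Df|_C$, and
\[\Delta^2=\deg\Qc-C^2=-3(d-1)(d-2).\]

Let $(x,y)$ be a singular point of $W_f$. Then $x\neq y$ both lie in $C$, so there are finitely many such points by Lemma~\ref{lm:birational}. Moreover, $D_xf$ and $D_yf$ have the same image. We can thus use the same coordinate $z$ in \eqref{eq:local} at both points, and $W_f=\{\varphi(z,s)-\tilde\varphi(z,t)=0\}$. The Hessian of this equation has rank at least $2$. This is clear if $\varphi_{ss}\tilde\varphi_{tt}\neq0$. If, say, $\varphi_{ss}=0$, then the minor in $(z,s)$ is $-\varphi_{zs}^2\neq0$. The singularity is therefore of type $A_n$.

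Consequently, $S\to W_f$ is crepant and $\chi(\Oc_S)=\chi(\Oc_{W_f})$. The dualizing sheaf of $Y_f$ has class $3(d-2)h$, which gives the formula for $K_S$. Hence $K_S\cdot h>0$ and
\[K_S^2=3(d-1)(d-2)(3d^2-3d-13)>0.\]
The polynomial ring is free over $\Cb[F_0,F_1,F_2]$, which gives $f_*\Oc=\Oc\oplus\Oc(-1)^{a}\oplus\Oc(-2)^{b}$ with $a=\frac12(d-1)(d+4)$ and $b=\frac12(d-1)(d-2)$. So $\chi(\Oc_{Y_f})=\chi(f_*\Oc\otimes f_*\Oc)=1+2ab+3b^2$, and
\[\chi(\Oc_S)=\chi(\Oc_{Y_f})-1+\chi(\Oc_C)=\tfrac14(d-1)(d-2)(5d^2-3d-20).\]
By Noether's formula,
\[3c_2(S)-K_S^2=36\chi(\Oc_S)-4K_S^2=3(d-1)(d-2)(3d^2+3d-8)\leq9d^4.\qedhere\]
\end{proof}

\section{Explicit sparsity: proof of the main results}\label{sec:proofs}

\subsection{Critical relations are short}
Let $\check\Pb^k$ be the space of hyperplanes. We denote by $\Lambda_f\subset\Pb^k\times\check\Pb^k$ the subscheme defined by the $k+1$ equations $\xi\cdot DF(x)=0$. Its projection to $\Pb^k$ is $\Crit(f)$. Its fiber over a hyperplane $L$ is the singular scheme of $f^*L$.

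\begin{lemma}\label{lm:nonempty}
For every $n$, the set of $f\in\End_d^k$ such that $P_n(f)$ is reduced is Zariski open, defined over $\Qb$, and non-empty.
\end{lemma}

\begin{proof}
The first two properties follow from the formula in terms of resultants.

For a general $f$, the hypersurface $\Crit(f)$ is irreducible, see \cite{IRS,OW}. Here is a short argument. For fixed $(x,\xi)$, the equations of $\Lambda_f$ are independent linear conditions on $F$. So for a general $f$, the scheme $\Lambda_f$ is smooth of dimension $k-1\geq1$. Being a complete intersection of ample divisors, it is connected, hence irreducible.

Thus, for a general $f$, each $(f^i)_*R_f$ is a multiple of a prime divisor. These divisors have distinct degrees $r(d-1)d^{i(k-1)}$. Being divisible by an integer at least $2$ is a closed condition on a divisor. It therefore suffices to find, for each $i\geq1$, one map $f$ such that $R_f$ and $(f^i)_*R_f$ have a component of multiplicity one. Take
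\[f(z,w_2,\ldots,w_k):=\left(p(z)+w_2+\cdots+w_k,\,w_2^d,\ldots,w_k^d\right),\qquad p(z):=z^{d-1}(z-a).\]
The point $c:=(d-1)a/d$ is a simple critical point of $p$. For $|a|$ large, we have $p^m(c)\notin\{0,c\}$ for all $m\geq1$. The hyperplane $\{z=c\}$ has multiplicity one in $R_f$, and
\[f^i(c,w)=\left(p^i(c)+\lambda(w_2+\cdots+w_k)+O(\|w\|^2),\,w_2^{d^i},\ldots,w_k^{d^i}\right)\]
with $\lambda=(p^{i-1})'(p(c))\neq0$. The first coordinate is not invariant under any non-trivial multiplication of the $w_j$ by roots of unity. So $f^i$ maps $\{z=c\}$ birationally onto its image. This image does not contain the origin, unlike that of $\{z=0\}$. The remaining critical hyperplanes, namely $\{w_j=0\}$ and the one at infinity, are totally invariant. Hence $f^i(\{z=c\})$ has multiplicity one in $(f^i)_*R_f$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tm:short}]
By Lemma~\ref{lm:nonempty}, only the first assertion remains to be proved. Assume by contradiction that the first $n$ for which $P_n(f)$ is not reduced satisfies $n\geq37$ and $n\geq k+15$. Let $\Gamma$ be a critical relation $f^n(x)=f^b(y)$. Its two projections are components $C_1$ and $C_2$ of $\Crit(f)$. By minimality, for $1\leq i<n$ the map $f^i$ sends each of them birationally onto a hypersurface which is not critical.

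\step{Step 1: The relation has small degree.} We have $\deg f^n(C_1)\geq d^{n(k-1)-k}$. Since $\deg R_f<d^k$, we also have $\deg f^b(C_2)<d^{b(k-1)+k}$. These hypersurfaces are equal, so $(n-b)(k-1)<2k$, and $n-b\leq3$.

Let $\hat\Gamma$ be a resolution of $\Gamma$, with canonical class $K$. Let $h_0:=x^*\Oc(1)$ and $a:=h_0^{k-1}$. A general point $(x,y)\in\Gamma$ is determined by $x$ and by $f^{b-1}(y)$, which lies in $f^{-1}(f^n(x))$. Hence $a\leq d^k\deg C_1\leq rd^{k+1}$.

For $i\geq0$ and $t:=d^i$, the preimage of a general plane under $f^i\circ x$ is a smooth irreducible curve $\gamma_i\subset\hat\Gamma$. By adjunction,
\begin{equation}\label{eq:adjunction}
\ell(\gamma_i)=t^{k-2}\,K\cdot h_0^{k-2}+(k-2)t^{k-1}a.
\end{equation}
Since $y^*\Oc(1)\equiv d^{n-b}h_0$, the curve $\gamma_0$ is birational to a curve of degree at most $(1+d^3)a$ in the Segre embedding. This gives
\begin{equation}\label{eq:Kbound}
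K\cdot h_0^{k-2}\leq\ell(\gamma_0)\leq(1+d^3)^2a^2\leq d^7a^2\leq rd^{k+8}a.
\end{equation}

\step{Step 2: Pushing the relation forward.} Let $\mathcal Z:=(f^{n-7},f^{b-7})(\Gamma)\subset Y_{f^7}$. By minimality of $n$, the map $\Gamma\to\mathcal Z$ is birational. For the same reason, at a general $(x,y)\in\mathcal Z$, the map $f^7$ is \'etale at $x$ and $y$, and $f^6(x)\neq f^6(y)$.

The curve $Z$ of Proposition~\ref{prop:degree} is birational to $\gamma_{n-7}$, and $h\cdot Z=t^{k-1}a$ with $t=d^{n-7}\geq d^{k+8}$. By \eqref{eq:adjunction} and \eqref{eq:Kbound}, we get $\ell(Z)\leq(r+k-2)\,h\cdot Z$. The proposition thus applies, and gives
\[d^{30(k-1)}\leq h\cdot Z\leq120(k+1)\,d^{7(k+1)}.\]
But $7(k+1)\leq21(k-1)$ and $120(k+1)<2^{9(k-1)}$ for all $k\geq2$. This is a contradiction.
\end{proof}

\subsection{The critical curve of a PCF map of $\Pb^2$}

\begin{proof}[Proof of Theorem~\ref{tm:smooth}]
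Assume by contradiction that $f$ is PCF and that $C=R_f$ is smooth. By Lemma~\ref{lm:birational}, the curve $B:=f(C)$ has degree $3d(d-1)$ and normalization $C$. A curve of genus at least $2$ has no endomorphism of degree greater than one. So neither $C$ nor $B$ is periodic. The finite set of irreducible curves $\mathcal P:=\{f^i(C):i\geq1\}$ therefore satisfies $C\notin\mathcal P$ and $f(\mathcal P)=\mathcal P\setminus\{B\}$.

\step{Step 1: The degree has to drop.} For $V\in f(\mathcal P)$, let $V^-$ be the union of the curves of $\mathcal P$ which are mapped onto $V$. Set $e_V:=\deg V$ and $s_V:=\deg V^-$. The map $V^-\to V$ has degree $\delta_V=ds_V/e_V\leq d^2$.

The function $\phi(t):=\max\{t-50d,0\}$ is superadditive on $[0,\infty)$, and each curve of $\mathcal P$ lies in exactly one $V^-$. Hence
\[\sum_{V\in f(\mathcal P)}\big(\phi(s_V)-\phi(e_V)\big)\geq\phi(\deg B)=d(3d-53).\]
Let $\mathcal I$ be the set of $V$ whose term in this sum is positive. For $V\in\mathcal I$ we have $s_V>e_V$ and $s_V>50d$. Therefore $\delta_V>d$ and $e_V>50$. Moreover, $\sum_{V\in\mathcal I}(s_V-e_V)\geq d(3d-53)$.

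\step{Step 2: A curve of large degree and small genus.} Let $S$ be as in Lemma~\ref{lm:invariants}. For $V\in\mathcal I$, let $Z_V\subset S$ be the strict transform of the union of the curves contained in $W_f\cap(V^-\times V^-)$. It has degree $\delta_V-1$ over $V^-$, so
\[h\cdot Z_V=(\delta_V-1)s_V\geq(d-1)\frac{s_V^2}{e_V}\geq4(d-1)(s_V-e_V).\]
We have $Z_V\leq x^*V^-$, and $\Delta$ is not a component of $x^*V^-$. Thus
\[\Delta\cdot Z_V\leq3(d-1)s_V\leq3\,h\cdot Z_V.\]

By the Riemann--Hurwitz formula, the ratio $\ell/\deg$ of the curve $f^i(C)$ is at most $3(d-2)/d^i$. So $\ell(V^-)\leq3s_V$, and the map between the normalizations of $V^-$ and $V$ has total ramification at most $3s_V+2\delta_V$. The normalization of $Z_V$ is the off-diagonal part of the normalized fibered square of this map. Its ramification over the first factor is thus at most $\delta_V-1$ times as large. We obtain
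\[\ell(Z_V)\leq(\delta_V-1)(6s_V+2\delta_V)=\Big(6+\frac{2d}{e_V}\Big)h\cdot Z_V.\]

Let $Z:=\sum_{V\in\mathcal I}Z_V$, which is reduced, and let $\zeta:=h\cdot Z$. As $d\geq250$, the above estimates give
\begin{align*}
\zeta&\geq4d(d-1)(3d-53)\geq11.1\,d^3,\\
K_S\cdot Z&\geq(3d-9)\zeta\geq2.964\,d\zeta,\\
\ell(Z)&\leq(6+d/25)\zeta\leq0.064\,d\zeta.
\end{align*}

\step{Step 3: Conclusion.} We apply Proposition~\ref{prop:orbifold} with $\Fc=\Omega^1_S$ and $\alpha:=3d^3/\zeta\leq0.271$. It reads
\[\left(2-\tfrac32\alpha\right)\alpha\,K_S\cdot Z\leq\left(3c_2(S)-K_S^2\right)+\left(3-\tfrac32\alpha\right)\alpha\,\ell(Z)+\tfrac12\alpha^2Z^2.\]
The left-hand side is at least $1.593\cdot3\cdot2.964\,d^4>14.16\,d^4$. By the Hodge index theorem, $Z^2\leq\zeta^2/(d^2-1)$. So the right-hand side is at most $(9+0.58+4.51)d^4=14.09\,d^4$. This is a contradiction.
\end{proof}

\begin{example}\label{ex:lattes}
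The conclusion of Theorem~\ref{tm:smooth} fails for $d=2$, as a classical Latt\`es map shows (see \cite{Rong} for these maps). Let $E$ be an elliptic curve with an endomorphism $\lambda$ of degree $2$, with kernel $\{0,\tau\}$. The quotient of $\{(a,b,c)\in E^3:a+b+c=0\}$ by $\mathfrak S_3$ is the linear system $|3\cdot0|\simeq\Pb^2$. On it, $\lambda$ induces an endomorphism $f$ of topological degree $4$, so $d=2$.

The quotient map ramifies along $\{a=b\}$ and not along $\{a-b=\tau\}$. Hence the image $C$ of the latter curve is critical for $f$. It is birational to $E/\tau$, so it has genus one. Since $\deg R_f=3$, the curve $C$ is a smooth cubic and $R_f=C$. Finally, $f(C)$ is the image of $\{a=b\}$, which is invariant. Thus $f$ is PCF.
\end{example}

\subsection{Self-tangency in dimension at least three}
Let $V\subset\Pb^k$ be an irreducible hypersurface. Take a smooth projective variety, generically finite over $V$, on which the Gauss map $\xi_V:V\dashrightarrow\check\Pb^k$ is a morphism. If $h$ is the hyperplane class and $\gamma_V:=\xi_V^*\Oc(1)$, we set
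\[\mu(V):=\frac{\gamma_V\cdot h^{k-2}}{h^{k-1}}.\]
This number does not depend on the model.

Let $V':=f(V)$, and work on a model of $V$ on which $\xi_V$ and $\xi_{V'}\circ f$ are both morphisms. If $V\not\subset\Crit(f)$, the covector $\xi_{V'}\cdot DF$ is a non-zero multiple of $\xi_V$. It thus vanishes, as a scheme, along an effective divisor $T$ such that
\begin{equation}\label{eq:gauss}
\gamma_V+T\equiv\gamma_{V'}+(d-1)h.
\end{equation}

\begin{lemma}\label{lm:mu}
If $V$ is periodic under $f\in\End_d^k$, then $\mu(V)\leq k$.
\end{lemma}

\begin{proof}
We claim that $d\mu(V')\leq\mu(V)+k(d-1)$ for every $V$. If $V\not\subset\Crit(f)$, multiplying $\xi_{V'}\cdot DF$ by the adjugate matrix of $DF$ shows that $T$ is bounded by the pull-back of $R_f$. The claim then follows from \eqref{eq:gauss}. If $V\subset\Crit(f)$, then $DF$ has corank one at the generic point of $V$. So $\xi_{V'}$ is given by a row of the adjugate matrix, which has degree $k(d-1)$, and the claim holds again. It remains to choose for $V'$ the member of the cycle where $\mu$ is maximal.
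\end{proof}

\begin{proof}[Proof of Theorem~\ref{tm:tangency}]
The property in the statement means that some subscheme $\zeta$ of length $2$ is contained both in a fiber of $f$ and in the singular scheme of some $f^*L$. This is a closed condition on $f$.

To see that it is strict, fix $\zeta$ and $L=\{x_0=0\}$. If $\zeta$ is reduced, the property imposes $2k+2$ conditions on $F_0$ and $k-1$ conditions on $(F_1,\ldots,F_k)$, while the pairs $(\zeta,L)$ depend on $3k$ parameters. If $\zeta$ is not reduced, these numbers are $2k+1$, $k-1$ and $3k-1$. In both cases, there are more conditions than parameters.

Assume now that $f$ is PCF and does not have this property. Then the finite map
\[\iota:\Lambda_f\longrightarrow\Pb^k\times\check\Pb^k,\qquad(x,\xi)\longmapsto(f(x),\xi)\]
has fibers of length at most one, so it is a closed embedding. The map $f$ has a periodic hypersurface, of period $p$ say, on which $f^p$ has degree $d^{p(k-1)}$. So its cycle contains a hypersurface $V$ on which $f$ is not birational. Choose a component of dimension $k-1$ of $Y_f\cap(V\times V)$ which is not the diagonal. Let $\mathcal Z$ be a smooth model of it on which $\xi_V\circ x$, $\xi_V\circ y$ and $\xi:=\xi_{V'}\circ f\circ x$ are morphisms. Denote by $\gamma_1,\gamma_2,\gamma'$ the corresponding nef classes.

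If $V$ were critical, the points $(x,\xi)$ and $(y,\xi)$ would both lie in $\Lambda_f$, contradicting the injectivity of $\iota$. So $V$ is not critical. The preimages of $\Lambda_f$ under $(x,\xi)$ and $(y,\xi)$ are then two divisors $T_1$ and $T_2$ as in \eqref{eq:gauss}. After further blow-ups, we can assume that the scheme $T_1\cap T_2$ is a divisor $M$. Then $T_1-M$ and $T_2-M$ are effective and disjoint. By \eqref{eq:gauss}, the class
\[\eta:=\gamma'+(d-1)h-M\equiv\gamma_1+(T_1-M)\equiv\gamma_2+(T_2-M)\]
is therefore nef, and $(\eta-\gamma_1)\cdot(\eta-\gamma_2)=0$.

Since $\iota$ is a closed embedding, we have $x=y$ on the scheme $M$. Some $x_iy_j-x_jy_i$ is not identically zero on $\mathcal Z$, so $2h-M$ is pseudo-effective. Hence so is $\eta-(d-3)h$.

We now use $k\geq3$ to intersect everything with $h^{k-3}$. By \eqref{eq:hodge} and Lemma~\ref{lm:mu},
\[(d-3)\,\eta\cdot h\leq\eta^2\leq\eta\cdot(\gamma_1+\gamma_2)\leq4\mu(V)\,\eta\cdot h\leq4k\,\eta\cdot h.\]
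As $\eta\cdot h\geq(d-3)h^2>0$, this gives $d\leq4k+3$, a contradiction.
\end{proof}

\end{document}
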